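# Combinatorial Auctions with Bounded Bids and Few Rounds

Claude

*Autonomous unpublished manuscript*

## Abstract

We consider auctions of $m$ items in which every bid is limited to polynomially many bits, and ask how much welfare can be guaranteed in a given number of rounds. For sealed-bid auctions among submodular bidders, the optimal approximation ratio is $m^{1/5}$ up to logarithmic factors, and the same holds for gross substitutes. This settles a question of Dobzinski, Nisan and Oren. For subadditive and XOS bidders we determine the optimal ratio for every number $r$ of rounds: it is $m^{1/(2r+2)}$, again up to logarithmic factors. Finally, a new family of matroids shows that the ratio remains $m^{\Theta(1/r)}$ for every fixed $r$ even with gross substitutes.

## 1. Introduction

Two questions arise whenever bidders cannot report their preferences in full. How much welfare is lost when each bidder submits one short bid? And how much of it is recovered by further rounds? Blumrosen, Nisan, and Segal (2007) answered both for a single item. The loss falls quadratically in the number of possible bids, and interaction saves at most a linear factor in communication.

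This paper addresses the same questions for many items. A valuation now consists of $2^m$ numbers, so even a bid of polynomial length is severely bounded. With unlimited interaction, polynomial communication gives full efficiency for gross substitutes (Nisan & Segal, 2006) and half the optimal welfare for subadditive bidders (Feige, 2009). Dobzinski, Nisan, and Oren (2014) showed that sealed bids do much worse for subadditive bidders. They named the sealed-bid ratio for submodular or gross-substitutes bidders as their "most intriguing open question".

Our results, for bids of polynomial length, are as follows. A tilde hides logarithmic factors.

- **The sealed-bid ratio for substitutes is $\tilde\Theta(m^{1/5})$.** The upper bound holds for all submodular bidders (Theorem 4.1). The lower bound holds already for matroid rank valuations (Theorem 5.5).

- **The $r$-round ratio for subadditive bidders is $\tilde\Theta(m^{1/(2r+2)})$.** The lower bound holds already for XOS bidders (Theorems 3.1 and 5.4).

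- **Substitutes are easier, but still need many rounds.** For submodular bidders, $r$ rounds give $\tilde O(m^{1/(2r+3)})$. For matroid rank valuations and fixed $r$, the ratio is at least $m^{\Omega(1/r)}$, and a polylogarithmic ratio requires $\Omega(\log^{1/3}m)$ rounds (Theorem 6.1).

These results concern information alone. We do not claim that the protocols are incentive compatible, or that the bids can be computed efficiently. The lower bounds apply whatever the bidders' incentives are.

**Example 1.** *The exponents come from the following informal count. Take $\alpha$ bidders and $\alpha^2$ items, where each bidder wants his own $\alpha$ items. An auctioneer who cannot tell who wants what loses a factor $\alpha$. To keep a bidder from telling her, hide these items in a larger set that contains very many equally convincing bundles. An XOS bidder can be confused by about $\alpha^3$ items, while a submodular bidder needs about $\alpha^4$. The added items must matter little for welfare, so they are shared by many groups of bidders, in a market that is $\alpha$ times larger still. This gives $m\approx\alpha^4$ and $m\approx\alpha^5$, respectively.*

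The closest earlier work is that of Dobzinski et al. (2014). For subadditive bidders they placed the sealed-bid exponent between $1/4$ and $1/3$, and gave an $r$-round protocol with exponent $1/(r+1)$. Assadi (2017), building on Alon, Nisan, Raz, and Weinstein (2015), proved a lower bound with exponent $1/(2r+1)$ for *estimating* the optimal welfare. It implies exponent $1/(2r+3)$ for finding an allocation. He suggested that the sealed-bid exponent might be $1/4$, since allocating can be easier than estimating (Braverman, Mao, & Weinberg, 2018). Our auctioneer indeed does not learn how good her allocation is.

For gross substitutes, Dobzinski, Ron, and Vondrák (2022) proved a sealed-bid lower bound with exponent $1/16$, using the matroids of Balcan and Harvey (2018). Qiu (2026) refined their instances to obtain exponent $1/7$ for deterministic dominant-strategy mechanisms. For submodular bidders we know of no earlier sealed-bid exponent below $1/3$, and of no lower bound growing with $m$ for two or more rounds.

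Section 2 gives the model. Sections 3 and 4 present the protocols. Section 5 proves the matching lower bounds, and Section 6 treats multi-round auctions with substitutes.

## 2. The Model

### 2.1 The Bidders and the Protocol

There are $n$ bidders and a set $M$ of $m$ items, where $m$ exceeds a suitable absolute constant. Bidder $i$ has a private monotone valuation $v_i:2^M\to\mathbb R_+$ with $v_i(\emptyset)=0$. We assume that the binary exponent of $v_i(M)$ can be written in $O(m)$ bits. We write $v(X\mid Y)=v(X\cup Y)-v(Y)$.

A valuation is *subadditive* if $v(X\cup Y)\le v(X)+v(Y)$. It is *XOS* if it is a maximum of nonnegative additive functions, and *submodular* if $v(X\cup Y)+v(X\cap Y)\le v(X)+v(Y)$. A *matroid rank valuation* is a submodular valuation in which every marginal value of an item is $0$ or $1$. The following inclusions are standard (Lehmann, Lehmann, & Nisan, 2006; Balcan & Harvey, 2018), and they are all we use about gross substitutes:
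$$\text{matroid rank}\subset\text{gross substitutes}\subset\text{submodular}\subset\text{XOS}\subset\text{subadditive}.$$

**Definition 1.** *In each round of an $r$-round protocol with $t$-bit bids, all bidders simultaneously publish $t$ bits. A bid may depend on the bidder's valuation, on earlier bids and on random coins. After the last round the auctioneer chooses, possibly at random, disjoint bundles $X_1,\dots,X_n$. A sealed-bid auction is a protocol with $r=1$.*

### 2.2 The Optimality Criterion

**Definition 2.** *A protocol has ratio $\beta$ for a class of valuations if $E\sum_i v_i(X_i)\ge \mathrm{OPT}/\beta$ on every profile from the class, where $\mathrm{OPT}$ is the maximal welfare.*

Our upper bounds hold for every $n$, and our lower bounds use $n\le m$ bidders. For the upper bounds, a standard bucketing step, also used by Dobzinski et al. (2014), removes differences in scale.

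**Definition 3.** *A set $S$ is supported for $v$ if $v(T)\ge|T|$ for all $T\subseteq S$. In the unit-price problem an integer $k$ is known, and an unknown set $W$ of winners have disjoint supported sets $S_i$ of size $k$. We write $K=k|W|$.*

**Lemma 2.1.** *Suppose that for every $k$ the unit-price problem has an $r$-round protocol with $t$-bit bids and expected welfare at least $K/\beta$. Then there is an $r$-round protocol with $O(t\log^2m+m)$-bit bids and ratio $O(\beta\log^2m)$ for XOS or submodular bidders. For subadditive bidders the ratio is $O(\beta\log^3m)$.*

*Proof.* For an XOS valuation $v$ and a bundle $O$, there are nonnegative item prices that sum to at most $v(T)$ on every $T\subseteq O$, and to $v(O)$ on $O$. For a subadditive valuation the same holds with total $v(O)/O(\log m)$ (Dobzinski, 2007; Bhawalkar & Roughgarden, 2011).

Take such prices for the optimal bundles and round them down to powers of two. Let $V=\max_i v_i(M)$, and discard the prices below $V/m^2$, which total at most $\mathrm{OPT}/m$. Split each bundle by price, and trim the size of each part down to a power of two. A constant fraction of the total price survives. The parts with price $p$ and size $k$ form a unit-price problem for the valuations $v_i/p$.

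Run the protocols for all pairs $(p,k)$ in parallel. Bidder $i$ joins those with $v_i(M)/m^2\le p\le v_i(M)$, which include all those in which he is a winner. Let $p^*$ be the highest price in use. The auctioneer implements a uniformly random one of the $O(\log^2m)$ pairs with $p^*/m^2\le p\le p^*$. □

## 3. Auctions for Subadditive Bidders

**Theorem 3.1.** *For every $r\ge1$ there is an $r$-round protocol with $O(m\log^3m)$-bit bids and ratio $O(r^2m^{1/(2r+2)}\log^3m)$ for subadditive bidders.*

The protocol narrows down the items that each bidder competes for. A bidder with many disjoint options is easy to serve, as Dobzinski et al. (2014) observed. Likewise, an item that appears in many bidders' options is easy to sell. Each observation gains a factor $\alpha$ per round.

Consider the unit-price problem, and fix an integer $\alpha\ge2$. If $k\le 8r\alpha$, the bidders list their supported singletons, and a maximum matching has welfare at least $|W|\ge K/(8r\alpha)$. So assume $k>8r\alpha$. A *piece* is a supported set of size $z=\lceil k/(8r)\rceil\ge\alpha$. Put
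$$\sigma_s=\frac{m}{z\,\alpha^{2s-1}}.$$

Initially every bidder is *active* and has *region* $R_i=M$. Round $s$ proceeds as follows.

1. Each active bidder collects disjoint pieces inside $R_i$, until he has at least $\sigma_s$ of them or no further piece exists. He publishes these pieces.
2. A bidder with at least $\sigma_s$ pieces *retires*. For each bidder who stays active, let $H_i$ be the union of his pieces.
3. An item is *crowded* if it lies in more than $\sigma_s/\alpha$ of the sets $H_i$. The new region $R_i$ is $H_i$ without the crowded items.

After round $r$ we have $|H_i|<m/\alpha^{2r-1}$, and each item lies in at most $m/\alpha^{2r+1}$ regions.

**Lemma 3.2.** *From these bids the auctioneer can construct $2r$ lotteries over allocations such that either their expected welfares sum to at least $K/(128r\alpha)$, or after round $r$,*
$$\sum_{i\in W\text{ active}}|S_i\cap R_i|\ge K/2.\tag{1}$$

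*Proof.* We construct two lotteries for each round $s$.

The first serves the bidders who retire in round $s$. For $s=1$, it serves only $\lfloor m/z\rfloor$ of them if there are more. Note that $|W|\le\lfloor m/z\rfloor\le\alpha\sigma_1$. For $s>1$ we have $\sigma_{s-1}/\alpha=\alpha\sigma_s$. So in both cases an item lies in the regions of at most $\alpha\sigma_s$ served bidders.

Each served bidder independently requests a uniformly random one of his pieces with probability $1/(2\alpha)$. He receives the items in it that nobody else requests. An item gets at most $1/2$ a request in expectation, so each served bidder has expected value at least $z/(4\alpha)$.

In the second lottery, each bidder who stays active independently requests at most one of his pieces, each with probability $1/\sigma_s$. Every requested item goes to one of its requesters. A crowded item is requested with probability at least $1-e^{-1/\alpha}\ge1/(2\alpha)$, and the welfare is at least the number of allocated items.

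Thus the first alternative holds if more than $|W|/4$ winners retire, or if more than $K/8$ items are ever crowded. Suppose neither happens. In each round, a winner who stays active has at most $z-1$ items of $S_i\cap R_i$ outside $H_i$, since otherwise he could collect another piece. Over all rounds this costs him at most $k/8$ items. The sum in (1) is therefore at least $3K/4-K/8-K/8$. □

*Proof of Theorem 3.1.* Take $\alpha=\lceil m^{1/(2r+2)}\rceil$, so that each item ends in at most $\alpha$ regions. Add one more lottery, which gives each item to a uniformly random bidder whose region contains it. Under (1), its expected welfare is at least $K/(2\alpha)$. A uniformly random one of the $2r+1$ lotteries thus has expected welfare $\Omega(K/(r^2\alpha))$. Apply Lemma 2.1. □

## 4. Auctions for Submodular Bidders

**Theorem 4.1.** *For every $r\ge1$ there is an $r$-round protocol with $O(m^2\log^3m)$-bit bids and ratio $O(r^2m^{1/(2r+3)}\log^2m)$ for submodular bidders. In particular, sealed bids achieve ratio $O(m^{1/5}\log^2m)$.*

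We run the rounds of Section 3 with $\alpha=\lceil m^{1/(2r+3)}\rceil$. A bidder who stays active in the last round knows his final set $H_i$ when he bids, and $|H_i|\le\alpha^4$. He adds to this bid a short description of the parts of $H_i$ that are worth little to him.

### 4.1 Describing the Sets of Low Value

Fix one such bidder, with valuation $f$ and set $H$. The *capacity* $\operatorname{cap}(C)$ of $C\subseteq H$ is the largest size of a supported subset of $C$. For a supported set $S$ and any set $Z$, submodularity gives
$$|S|\le f(Z)+\sum_{x\in S}f(x\mid Z).\tag{2}$$

**Definition 4.** *A set $A\subseteq H$ is $b$-thin if it has a witness $Z\subseteq H$ such that $f(Z)\le b$ and $f(x\mid Z)\le 1/(4\alpha)$ for all $x\in A$.*

By (2), a $b$-thin set has capacity at most $2b$. There may be exponentially many thin sets, but a short list nearly covers each of them.

**Lemma 4.2.** *For every $b\ge1$ there is a list of at most $|H|+2$ subsets of $H$ with the following property. Every $b$-thin set is covered, except for at most $5\alpha^2b$ items, by listed sets of total capacity at most $4\alpha b$.*

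*Proof.* Let $H'$ be the union of the $b$-thin sets. Choose a distribution $\mu$ on $b$-thin sets that maximizes $\sum_{x\in H'}\log p_x$, where $p_x$ is the probability that the set contains $x$. (A similar volume maximization underlies the approximation of Goemans, Harvey, Iwata, and Mirrokni, 2009.) By Carathéodory's theorem, we may assume that $\mu$ has at most $|H|+1$ sets in its support. Put $\omega(X)=\sum_{x\in X}1/p_x$. Shifting mass toward a $b$-thin set $A$ cannot improve the objective, so
$$\omega(A)\le|H'|\le\alpha^4.$$

Draw $P_1,\dots,P_\alpha$ independently from $\mu$, and let $Z$ be the union of their witnesses. Then $f(Z)\le\alpha b$. Define
$$C_0=\{x\in H: E\,f(x\mid Z)\le1/2\}.$$
Taking expectations in (2) gives $\operatorname{cap}(C_0)\le2\alpha b$. The list consists of $C_0$ and the support of $\mu$.

Let $A$ be $b$-thin. Repeat the following $\alpha$ times: delete from $A$ the set in the support of $\mu$ that covers the largest remaining $\omega$-weight. Call the remainder $R$. For every $P$ in the support, each step deleted weight at least $\omega(R\cap P)$. Hence $\omega(R\cap P)\le\alpha^3$. The deleted sets and $C_0$ have total capacity at most $4\alpha b$, so it remains to bound $|R\setminus C_0|$.

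From each $P_u$ independently select at most one item, choosing $x\in R\cap P_u$ with probability $1/(p_x\alpha^3)$. These probabilities sum to at most one. Let $Y$ be the set of selected items. Since $|Y|\le\alpha$, the witnesses of the $P_u$ and of $A$ give, respectively,
$$f(Y\mid Z)\le\tfrac14,\qquad f(Y)\le b+\tfrac14 .$$

Unconditionally, the $\alpha$ selections are independent, and each equals any given $x\in R$ with probability $\alpha^{-3}$. Adding them one at a time and using submodularity,
$$E\,f(Y)\ \ge\ \alpha\cdot\alpha^{-3}\sum_{x\in R}E\,f(x\mid Y).$$
Finally, $f(x\mid Z)\le f(Y\mid Z)+f(x\mid Y)$. So every $x\in R\setminus C_0$ has $E\,f(x\mid Y)>1/4$, and $|R\setminus C_0|\le4\alpha^2(b+1/4)\le5\alpha^2b$. □

### 4.2 The Allocation Rule

The bidder sends the lists of Lemma 4.2 for all powers of two $1\le b\le\alpha^2$, with the capacity of each listed set. This takes $O(m^2\log m)$ bits.

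Call $X\subseteq H$ *plausible* if $|X\cap C|\le\operatorname{cap}(C)$ for every listed $C$. The auctioneer can recognize plausible sets, and every supported subset of $H$ is plausible. A single plausible set may be worth very little. However, a random sample from a large union of them must have substantial value.

**Lemma 4.3.** *Let $A$ be a union of $\alpha$ plausible sets. Let $Z$ contain each item of $A$ independently with probability $1/\alpha$. Then $E\,f(Z)\ge|A|/(44\alpha^2)$.*

*Proof.* Let $b\ge1$ be a power of two. We first note that every $b$-thin subset of $A$ has at most $9\alpha^2b$ items. For $b\le\alpha^2$ this follows from Lemma 4.2, because $|A\cap C|\le\alpha\operatorname{cap}(C)$ for every listed $C$. For larger $b$ it follows from $|H|\le\alpha^4$.

For each outcome $Z$, the items $x\in A$ with $f(x\mid Z)\le1/(4\alpha)$ form a $b$-thin set for some power of two $1\le b\le1+2f(Z)$. Therefore
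$$|A|\le9\alpha^2\bigl(1+2f(Z)\bigr)+4\alpha\sum_{x\in A}f(x\mid Z).$$
By submodularity and independence,
$$E\,f(Z)\ \ge\ E\sum_{x\in Z}f(x\mid Z\setminus\{x\})\ \ge\ \frac1\alpha\sum_{x\in A}E\,f(x\mid Z).$$
Together these give $|A|\le9\alpha^2+22\alpha^2E\,f(Z)$, which suffices when $|A|\ge18\alpha^2$.

For smaller $A$, recall that every item of $H$ lies in a piece and so has value at least one. Hence $E\,f(Z)\ge\Pr[Z\ne\emptyset]\ge\frac12\min\{1,|A|/\alpha\}\ge|A|/(36\alpha^2)$. □

*Proof of Theorem 4.1.* The auctioneer builds a set $A_i$ for each active bidder in turn. An item is *full* once it lies in $\alpha$ of these sets. For bidder $i$ she makes $\alpha$ choices. Each is a largest plausible set among the items of $H_i$ that are neither full nor already chosen for him. She lets $A_i$ be their union.

She then allocates the items independently, giving $x$ with probability $1/\alpha$ to each bidder with $x\in A_i$. Let $w$ be the expected welfare of this lottery. By Lemma 4.3, and because the sets $S_i$ are supported,
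$$\sum_i|A_i|\le44\alpha^2w,\qquad\sum_{i\in W\text{ active}}|S_i\cap A_i|\le\alpha w.$$

At most $\sum_i|A_i|/\alpha$ items ever become full. For an active winner, the items of $(S_i\cap H_i)\setminus A_i$ that never become full form a plausible set. This set was available at each of his $\alpha$ choices, so its size is at most $|A_i|/\alpha$. Under (1) we conclude that
$$K/2\le\alpha w+44\alpha w+44\alpha w.$$
Choose uniformly among this lottery and those of Lemma 3.2, and apply Lemma 2.1. □

## 5. Matching Lower Bounds

All our lower bounds use one recursive market. Its structure and its analysis by round elimination follow Alon et al. (2015) and Assadi (2017). We first describe what the bidders know, and attach valuations afterwards.

### 5.1 A Market with Hidden Bundles

Given $m$ and $t$, put $N=tm^6$ and $\lambda=\lceil\log_2N\rceil$. The market has integer parameters $k$, $q\ge2$ and $\alpha\ge\max\{r,2\}$. They will be chosen so that it has at most $m$ items, and the remaining items are worthless to everyone.

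*Level 0.* There are $\alpha$ bidders, and the item set is $E_0=[k]\times[\alpha]$. Each row is matched to the bidders by an independent uniform bijection. The $k$ items matched to bidder $i$ form his *special bundle* $S_i$, which is also his *type*. Let $\nu_0$ be the law of one bidder's type.

*Level $s$.* Take sets $U_s$ and $E_s$ with $|U_s|=q|E_{s-1}|$ and $|E_s|=(\alpha q+q-1)|E_{s-1}|$. A type consists of:

- an injection $\psi:U_s\to E_s$;
- a list $\phi=(\phi_1,\dots,\phi_N)$ of injections $E_{s-1}\to U_s$;
- types $y_1,\dots,y_N$ of level $s-1$.

Under the law $\nu_s$ these components are independent, $\psi$ is uniform, and each $y_j$ has law $\nu_{s-1}$. The law of $\phi$ will be specified later. The market is drawn as follows.

1. Draw $\phi$ and an independent uniform index $j^*\in[N]$.
2. There are $\alpha q$ groups $G$ of bidders. Draw uniform injections $\iota_G:E_{s-1}\to E_s$ with disjoint images. The other items of $E_s$ are *common*.
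3. For each group, draw $\psi_G$ uniformly among the injections that satisfy $\psi_G\circ\phi_{j^*}=\iota_G$ and map the rest of $U_s$ onto the common items.
4. For each group, draw an independent market of level $s-1$. It supplies each member's $y_{j^*}$ and, through $\iota_G$, his special bundle. Draw his other $y_j$ independently from $\nu_{s-1}$. His type is $(\psi_G,\phi,y_1,\dots,y_N)$.

By symmetry under permutations of $E_s$, the map $\psi_G$ is uniform given $(\phi,j^*)$. So each type has law $\nu_s$, even given $j^*$. At level $r$ there are $n=\alpha(\alpha q)^r$ bidders, their special bundles are disjoint, and
$$|E_r|\le(1+1/\alpha)^r\,nk\le(1+2r/\alpha)\,nk\le3k\alpha(\alpha q)^r.\tag{3}$$

**Lemma 5.1.** *In the market of level $r$, every $r$-round protocol with $t$-bit bids satisfies $E\sum_i|X_i\cap S_i|\le2nk/\alpha$, even if bids may depend on the whole type.*

*Proof.* Let $\theta_s$ be the largest expected fraction of the special items that an $s$-round protocol assigns to their owners at level $s$. Clearly $\theta_0=1/\alpha$. We show that $\theta_s\le\theta_{s-1}+n\sqrt{t/N}$. This suffices, since $rn/m^3\le1/\alpha$.

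We may assume that the protocol is deterministic. Let $\Pi$ be the outcome of steps 1–3. Let $z_i$ be bidder $i$'s component $y_{j^*}$, and let $B_i$ be his first bid.

His components $y_1,\dots,y_N$ are independent of each other and of $\Pi$. For fixed $(\psi_G,\phi)$, the bid is a $t$-bit function of them, so their mutual informations with it sum to at most $t$. Since $j^*$ is uniform given $(\psi_G,\phi)$, we get $I(z_i;B_i\mid\Pi)\le t/N$.

Given $(\Pi,z)$ the bids are independent, and the law of $B_i$ depends only on $(\Pi,z_i)$. Consider a modified experiment in which each $B_i$ is instead drawn from its law given $\Pi$ alone. By Pinsker's inequality, the two laws of $(\Pi,z,B)$ are within total variation distance $n\sqrt{t/N}$.

Continue both experiments in the same way. Each bidder independently draws the rest of his type from its original law given $(\Pi,z_i,B_i)$, arbitrarily if this event is null. Rounds $2,\dots,s$ are then played after the first bids $B$. In the original experiment this reproduces the protocol.

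In the modified experiment, $(\Pi,B)$ is independent of $z$. So the bidders of a market of level $s-1$ can simulate it in $s-1$ rounds. They take the place of a uniformly random group $G$, draw $\Pi$, $B$ and the other groups with public coins, and receive the bundles $\iota_G^{-1}(X_i)$. The expected fraction in the modified experiment is therefore at most $\theta_{s-1}$. □

A type of level $r$ unfolds into an $N$-ary tree with at most $2^{r\lambda+1}$ nodes. Internal nodes carry maps $\psi$, edges carry maps $\phi_j$, and leaves carry types of level 0. Composing the maps above a node of level $s$ embeds its copy of $E_s$ in $E_r$.

The *decoy* of an internal node is the image of $E_s\setminus\psi(U_s)$. The decoy of a leaf with type $y$ is the image of $E_0\setminus y$. A node's decoy is disjoint from the decoys of its descendants.

The indices $j^*$ of the markets containing bidder $i$ determine his *true path* from the root to a leaf, and $S_i$ is the image of that leaf's type. By induction, his type has law $\nu_r$ given the true path. The $r+1$ decoys on this path avoid $S_i$, and together they contain all the other bidders' special items.

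**Proposition 5.2.** *Assign to each type a subadditive valuation in which every item is worth at most $1$ and every decoy at most $k/\alpha$. Suppose that each bidder has $v_i(S_i)=k$ with probability at least $1/2$. Then every $r$-round protocol with $t$-bit bids has ratio at least $\alpha/(12r)$.*

*Proof.* We have $E[\mathrm{OPT}]\ge nk/2$. By Lemma 5.1, the bidders' own special items contribute at most $2nk/\alpha$ to the expected welfare. The special items of others contribute at most $(r+1)k/\alpha$ per bidder. By (3), the remaining items contribute at most $2rnk/\alpha$. The total is at most $6rnk/\alpha$. □

### 5.2 XOS Bidders

For a set $T$ of nodes in bidder $i$'s tree, let $D_T$ be the intersection of their decoys.

**Lemma 5.3.** *Let the $\phi_j$ be independent uniform injections, and let $z\ge1$ be an integer. Then*
$$\Pr\bigl[|D_T\cap S_i|\ge z\bigr]\le\Bigl(\frac{ek}{zq^{|T|}}\Bigr)^z\ \text{ if }|T|\ge1,\qquad \Pr\bigl[|D_T|\ge z\bigr]\le\Bigl(\frac{e|E_r|}{zq^{|T|}}\Bigr)^z\ \text{ if }|T|\ge2.$$

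*Proof.* Condition on the true path. We may assume that no node of $T$ is an ancestor of another and, for the first bound, that $T$ avoids the true path. Otherwise the set in question is empty. In particular, the root is not in $T$.

Condition on the whole type except for the maps on the edges entering the nodes of $T$. In the first case this determines $S_i$. The images of the remaining maps are independent uniform subsets of density $1/q$. So a fixed set of $z$ items lies in $D_T$ with probability at most $q^{-|T|z}$. Take a union bound over the $z$-subsets of $S_i$, or of $E_r$. □

**Theorem 5.4.** *Every $r$-round protocol with $t$-bit bids has ratio $\Omega\bigl(\frac1r(m/\log(tm))^{1/(2r+2)}\bigr)$ for XOS bidders.*

*Proof.* Use independent uniform maps $\phi_j$, and set
$$b=r\lambda+2,\qquad\alpha=\Bigl\lfloor\tfrac13(m/b)^{1/(2r+2)}\Bigr\rfloor,\qquad k=\alpha b,\qquad q=6\alpha.$$
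The claim is trivial if $\alpha<\max\{r,2\}$. Otherwise (3) gives $|E_r|\le b(3\alpha)^{2r+2}\le m$.

Let $v_i(X)$ be the maximum of $|X\cap S|$ over the sets $S\subseteq E_r$ that meet each decoy in at most $b$ items. This valuation is XOS, items are worth at most $1$, and decoys at most $b$. By Lemma 5.3, a given decoy contains $b$ items of $S_i$ with probability at most $2^{-b}$. So $v_i(S_i)=k$ with probability at least $1/2$, and Proposition 5.2 applies. □

### 5.3 Sealed Bids and Matroid Rank Valuations

**Theorem 5.5.** *Every sealed-bid auction with $t$-bit bids has ratio $\Omega(m^{1/5}/\log^4(tm))$ for matroid rank valuations.*

The matroids of Balcan and Harvey give low rank to many nearly disjoint sets. Our decoys have about $\alpha^2$ items and must fit in about $\alpha^4$, so they overlap too much for that construction. We arrange for the overlaps to lie in *blocks* of logarithmic rank. A second matroid inside each block keeps the special item outside the span of the decoy.

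*Proof.* Set
$$b=11\lambda^2,\qquad\alpha=\bigl\lfloor(m/(12b^3))^{1/5}\bigr\rfloor,\qquad k=\alpha b,\qquad q=4k^2.$$
The claim is trivial if $\alpha<2\lambda^2$, so assume otherwise. By (3), $|E_1|\le12b^3\alpha^5\le m$. View $U_1$ as $2k^3$ blocks, each a copy of $[2\alpha]$. The following claim is proved in Appendix A.

**Claim 5.6.** *Each $j\in[N]$ can be given a set of $k$ blocks, and a set $Q_j\subset[2\alpha]$ of size $\alpha$, such that:*

*(a) every $J\subseteq[N]$ with $|J|\le2k$ uses at least $(k-\lambda)|J|$ blocks in total;*

*(b) any $\lambda+1$ of the sets $Q_j$ have at most $3\lambda$ common elements;*

*(c) $|Q_j\setminus Q_{j'}|\ge\lambda$ whenever $j\ne j'$.*

Fix $\phi_j$ so that it maps the $k$ rows of $E_0$ onto the copies of $Q_j$ in the $k$ blocks of $j$. For a given type, put $Y_j=\phi_j(y_j)$ and $D_j=\phi_j(E_0\setminus y_j)$. We construct a matroid rank function $v$ on $U_1$ with $v(D_j)\le b$ and $v(Y_j)=k$ for all $j$. Transfer it to $E_1$ by $\psi$, with all other items worthless. Proposition 5.2 then completes the proof.

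*Step 1: one block.* For each $j$ that uses the block, let $C_j$ be the part of $D_j$ in it. Thus $C_j$ is $Q_j$ without one element, which belongs to $Y_j$. For a set $J$ of such indices, let $C_J=\bigcap_{j\in J}C_j$, where $C_\emptyset$ is the whole block. Define
$$\gamma_J(X)=5\lambda-|J|+|X\setminus C_J|,\qquad\rho(X)=\min\Bigl\{|X|,\ \min_{|J|\le\lambda}\gamma_J(X)\Bigr\}.$$
Then $\rho(\emptyset)=0$, all marginals are $0$ or $1$, and $\rho\le5\lambda$.

We check submodularity for a pair $X,X'$. If $\rho(X)=|X|$, use $\rho(X\cup X')\le\rho(X')+|X\setminus X'|$ and $\rho(X\cap X')\le|X\cap X'|$. The case $\rho(X')=|X'|$ is symmetric. Otherwise let $J,J'$ attain the minima. Counting element by element,
$$\gamma_J(X)+\gamma_{J'}(X')\ge\gamma_{J\cap J'}(X\cup X')+\gamma_{J\cup J'}(X\cap X').$$
If $|J\cup J'|>\lambda$, then by (b) and $|J\cup J'|\le2\lambda$, the last term is at least $|X\cap X'|$. So in every case the right side is at least $\rho(X\cup X')+\rho(X\cap X')$.

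Taking $J=\{j\}$ gives $\rho(C_j)\le5\lambda-1$. On the other hand, $|Q_j\setminus C_J|\ge|J|$ whenever $|J|\le\lambda$. This is clear for $J\subseteq\{j\}$, and follows from (c) otherwise. Since $\alpha\ge5\lambda$, we get $\rho(Q_j)=5\lambda$. So the element of $Y_j$ in this block has marginal value $1$ over $C_j$.

*Step 2: all blocks.* Now let $\rho$ be the sum of the rank functions of the blocks. Following the pattern of Balcan and Harvey, define
$$\delta_J(X)=\rho\Bigl(X\cup\bigcup_{j\in J}D_j\Bigr)-\sum_{j\in J}\bigl(\rho(D_j)-b\bigr),\qquad v(X)=\min\Bigl\{k,\ \min_{|J|\le k}\delta_J(X)\Bigr\}.$$

Let $|J|\le2k$. By (a), there are at most $2\lambda|J|$ pairs consisting of an index in $J$ and a block that it shares with another index in $J$. Each block has rank at most $5\lambda$, so
$$\delta_J(X)\ge\delta_J(\emptyset)\ge(b-10\lambda^2)|J|=\lambda^2|J|.\tag{4}$$
Thus $v(\emptyset)=0$. All marginals of $v$ are $0$ or $1$, as this holds for each $\delta_J$.

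Submodularity for $X,X'$ is immediate if either set has value $k$. Otherwise let $J,J'$ attain the minima. Since $\rho$ is monotone and submodular,
$$\delta_J(X)+\delta_{J'}(X')\ge\delta_{J\cup J'}(X\cup X')+\delta_{J\cap J'}(X\cap X').$$
If $|J\cup J'|>k$, the first term on the right exceeds $k$ by (4). So the right side is at least $v(X\cup X')+v(X\cap X')$.

Finally, $v(D_j)\le\delta_{\{j\}}(D_j)=b$, and $\delta_\emptyset(Y_j)=k$. Let $1\le|J|\le k$. At least $k-2\lambda(|J|+1)$ blocks of $j$ are used by no other index in $J$. By Step 1, the element of $Y_j$ raises the rank in each of them. Hence
$$\delta_J(Y_j)\ge\lambda^2|J|+k-2\lambda(|J|+1)\ge k,$$
and $v(Y_j)=k$. □

## 6. Multi-Round Auctions with Substitutes

**Theorem 6.1.** *Every $r$-round protocol with $t$-bit bids has ratio at least $2^{-O(r^2)}(m/\log(tm))^{1/(29r)}$ for matroid rank valuations. In particular, with bids of polynomial length, a polylogarithmic ratio requires $\Omega(\log^{1/3}m)$ rounds.*

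Keeping the decoys nearly disjoint would square the size of the market at every level. We avoid this with a matroid construction that only needs intersections of *many* sets to be small. For a family $(D_j)$, write $D_T=\bigcap_{j\in T}D_j$, where $D_\emptyset$ is the ground set.

**Theorem 6.2.** *Let $d,\alpha,\ell$ be positive integers, and let $\tau=3\alpha\cdot256^{d^2}$. There is a positive integer $k\le\ell\tau^{6d}$ with the following property. Let $(D_j)$ be a finite family of subsets of a finite ground set, with $|D_T|\le\ell$ whenever $|T|=d+1$. Then there is a matroid rank function $v$ such that:*

*(i) $v(D_j)\le k/\alpha$ for all $j$;*

*(ii) $v(S)=k$ for every set $S$ of size $k$ that satisfies $|S\cap D_T|\le\max\{\ell,k/\tau^{|T|}\}$ whenever $1\le|T|\le d$.*

The rank of a set will be the cost of covering it by a small union of intersections $D_T$. To keep these unions small, we replace many similar intersections by their common core, as in the sunflower plucking of Razborov (1985). The costs are chosen so that this replacement never costs more.

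*Proof.* A *term* is a set of at most $d$ indices. For a term $T$, define
$$a(T)=\prod_{u=|T|}^{d-1}\bigl(3\alpha\cdot256^{du}\bigr),$$
and let $a(T)=0$ if $|T|>d$. For terms $T$ and $Q$, cancelling factors gives
$$a(T\cup Q)\,a(T\cap Q)\le256^{-d\,|T\setminus Q|\,|Q\setminus T|}\,a(T)\,a(Q).\tag{5}$$

A *formula* $F$ is an antichain of terms, and $\langle F\rangle$ is the set of terms that contain a member of $F$. Let $F\vee F'$ and $F\wedge F'$ consist of the minimal terms of $\langle F\rangle\cup\langle F'\rangle$ and of $\langle F\rangle\cap\langle F'\rangle$. Every member of $F\wedge F'$ has the form $T\cup T'$ with $T\in F$ and $T'\in F'$.

By Möbius inversion there are integers $c(Q)$, indexed by terms, with $\sum_{Q\supseteq T}c(Q)=a(T)$ for every term $T$. Put $\chi(F)=\sum_{Q\in\langle F\rangle}c(Q)$. Then $\chi(\{T\})=a(T)$, and
$$\chi(F\vee F')+\chi(F\wedge F')=\chi(F)+\chi(F').\tag{6}$$

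Let $w_P(F)=\sum_{T\in F,\,T\supseteq P}a(T)$, and let $w=w_\emptyset$. Call $F$ *$\Lambda$-light* if $w_P(F)\le\Lambda a(P)$ for every term $P$. Let $F$ be $\Lambda$-light and let $Q$ be a term. Grouping the members $T$ by $T\cap Q$ and using (5), we get
$$\sum_{T\in F}a(T\cup Q)\le2^d\Lambda\,a(Q).\tag{7}$$
If every member of $F$ is incomparable with $Q$, the right side improves to $128^{-d}\Lambda\,a(Q)$.

Also, $w_P(F\wedge F')\le\sum_{T\in F,\,T'\in F'}a(P\cup T\cup T')$. Applying (7) twice shows that the meet of a $\Lambda$-light formula and a $\Lambda'$-light formula is $4^d\Lambda\Lambda'$-light.

**Claim 6.3.** *If $F$ is $64^d$-light, then $w(F)/2\le\chi(F)\le w(F)$.*

*Proof.* We use induction on $|F|$, the empty formula being trivial. Take $Q\in F$, and put $F'=F\setminus\{Q\}$ and $F''=F'\wedge\{Q\}$. Both have fewer members than $F$. The improved form of (7) gives $w(F'')\le a(Q)/2$.

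We check that $F''$ is $1$-light. All its members contain $Q$, so it suffices to consider terms $P\supseteq Q$. If $P$ contains a member of $F'$, then $P\in\langle F''\rangle$. No member of $F''$ then strictly contains $P$, so $w_P(F'')\le a(P)$. Otherwise $P$ is incomparable with all members of $F'$, and the improved (7) gives $w_P(F'')\le a(P)/2$.

By induction, $0\le\chi(F'')\le a(Q)/2$. By (6), $\chi(F)=\chi(F')+a(Q)-\chi(F'')$. The induction hypothesis for $F'$ finishes the proof. □

Call $F$ *admissible* if $w_P(F)\le2^{d-|P|}a(P)$ for every term $P$. Formulas with at most one member are admissible. The join and the meet of two admissible formulas are $16^d$-light.

**Claim 6.4.** *For every $16^d$-light $F$ there is an admissible $F^*$ with $\langle F^*\rangle\supseteq\langle F\rangle$ and $\chi(F^*)\le\chi(F)$.*

*Proof.* If $F$ is not admissible, take a maximal term $P$ with $w_P(F)>2^{d-|P|}a(P)$. Then $P\notin\langle F\rangle$, since otherwise $w_P(F)\le a(P)$. So every $Q\in F\wedge\{P\}$ strictly contains $P$, and hence satisfies $w_Q(F)\le2^{d-|P|-1}a(Q)$. Each member of $F$ that contains $P$ contains such a $Q$. It follows that $w(F\wedge\{P\})>2a(P)$.

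The formula $F\wedge\{P\}$ is $64^d$-light, so Claim 6.3 gives $\chi(F\wedge\{P\})>a(P)$. By (6), $\chi(F\vee\{P\})<\chi(F)$.

Passing to $F\vee\{P\}$ replaces the members containing $P$, whose total weight exceeds $a(P)$, by $P$ itself. This increases no $w_{P'}$, so the formula stays $16^d$-light. Repeat the step. The process ends because $\langle F\rangle$ grows. □

We can now define the matroid. Put
$$A=16^da(\emptyset),\qquad k=\ell A^3a(\emptyset),\qquad g(x)=\ell A^2x(3A-x).$$
Since $a(\emptyset)\le\tau^d$, we have $k\le\ell\tau^{6d}$. Every $16^d$-light formula has at most $A$ members and satisfies $0\le\chi(F)\le A$. On $[0,A]$ the function $g$ is increasing, and $2\ell A^3x\le g(x)\le3\ell A^3x$. Let $D(F)=\bigcup_{T\in F}D_T$, and define
$$v(X)=\min_{F\text{ admissible}}\Bigl(g(\chi(F))+|X\setminus D(F)|\Bigr).$$
Clearly $v(\emptyset)=0$, and all marginals are $0$ or $1$. By Claim 6.4, allowing all $16^d$-light formulas does not change the minimum.

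For submodularity, let admissible $F,F'$ attain the minima for $X,X'$. Consider the integers $u=\chi(F\vee F')-\chi(F)$ and $u'=\chi(F\vee F')-\chi(F')$.

If $u\le0$, use $F\vee F'$ for $X\cup X'$ and $F'$ for $X\cap X'$. Neither the sum of the $g$-terms nor the total number of uncovered elements increases. The case $u'\le0$ is symmetric.

Otherwise $u,u'\ge1$, and we use $F\vee F'$ and $F\wedge F'$. By (6), the sum of the $g$-terms falls by $2\ell A^2uu'$. An element of $D(F)\cap D(F')$ outside $D(F\wedge F')$ lies in some $D_{T\cup T'}$ with $T\in F$, $T'\in F'$ and $|T\cup T'|>d$. There are at most $\ell A^2$ such elements, so the number of uncovered elements rises by at most $\ell A^2$. Hence $v$ is submodular.

For (i), we have $v(D_j)\le g(a(\{j\}))\le3\ell A^3a(\{j\})=k/\alpha$. For (ii), the hypothesis implies $|S\cap D_T|\le\ell A^3a(T)$ for every term $T$. So every admissible $F$ satisfies
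$$|S\cap D(F)|\le\ell A^3w(F)\le2\ell A^3\chi(F)\le g(\chi(F)).$$
Therefore $v(S)=|S|$. □

*Proof of Theorem 6.1.* Let $d=2r$ and $\ell=(r\lambda+1)(d+1)+1$. Take the largest integer $\alpha$ for which $\tau=3\alpha\cdot256^{d^2}$ is at most $(m/\ell)^{1/(29r)}$. The claim is trivial if $\alpha<\max\{r,2\}$. Otherwise use the market of Section 5.1 with independent uniform maps $\phi_j$, with $k$ from Theorem 6.2, and with $q=\tau^{14}$. By (3),
$$|E_r|\le\ell\tau^{27r+2}\le m.$$

We apply Lemma 5.3 to each nonempty set $T$ of at most $d+1$ nodes. If $|T|=d+1$, then $q^{|T|}=\tau^{28r+14}$, so $|D_T|>\ell$ with probability at most $2^{-\ell}$. If $|T|\le d$, then $|D_T\cap S_i|>\max\{\ell,k/\tau^{|T|}\}$ with probability at most $2^{-\ell}$, because $q\ge2e\tau$. There are at most $2^{\ell-1}$ sets $T$. So with probability at least $1/2$, none of these events occurs.

Give a type the valuation of Theorem 6.2 if its decoys satisfy the hypothesis of that theorem, and the zero valuation otherwise. Proposition 5.2 gives ratio at least $\alpha/(12r)$, as claimed. □

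## 7. Future Work

The exponent is now known for subadditive bidders with any number of rounds, and for submodular bidders with one round. For submodular bidders and fixed $r\ge2$ we only place it between $1/(29r)$ and $1/(2r+3)$. Likewise, the number of rounds they need for a polylogarithmic ratio lies between order $\log^{1/3}m$ and order $\log m$.

For a single item, Blumrosen et al. (2007) attained their optimal guarantees with deterministic allocations and dominant strategies. Our auctioneer uses a lottery, and we have not designed payments. It remains open which of the exponents above survive either requirement.

## Appendix A. Missing Proofs

**Proof of Claim 5.6.** Choose the sets of blocks and the sets $Q_j$ uniformly and independently. Recall that $N\le2^\lambda$ and $2\lambda^2\le\alpha\le2^{\lambda/2-1}$, and that $\lambda$ is large.

For (a), fix $J$ with $|J|=u\le2k$, and reveal its $uk$ blocks one at a time. Each repeats an earlier block with conditional probability at most $2k^2/(2k^3-k)\le2/k$. So $\lambda u$ or more repeats occur with probability at most
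$$\binom{uk}{\lambda u}(2/k)^{\lambda u}\le(2e/\lambda)^{\lambda u}.$$
Summing over $J$, property (a) fails with probability at most $\sum_{u\ge1}(4e/\lambda)^{\lambda u}$.

Property (b) fails with probability at most $N^{\lambda+1}(2\alpha)^{3\lambda}2^{-3\lambda(\lambda+1)}\le2^{-\lambda^2/2}$.

If (c) fails, some $Q_{j'}$ contains $\alpha-\lambda$ elements of another $Q_j$. This has probability at most $N^2\alpha^\lambda2^{-(\alpha-\lambda)}\le2^{2\lambda-3\lambda^2/2}$.

The three bounds sum to less than one. □
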